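\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gtop}{g_4^{\mathrm{top}}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\wt}{\widetilde}

\title[Cabling, Slice Genus, and Rational Slice Genus]{Knots of Large Slice Genus with Cables of Slice Genus One, and Rational Slice Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Schubert's formula, passing to the $(2,1)$-cable doubles the Seifert genus of a knot. It also doubles the slice genus of every knot with $\nu^+=g_4$. We show that in general it can lower the slice genus by an arbitrary amount: for every $n$ there is a knot of topological slice genus at least $n$ whose $(2,1)$-cable has smooth slice genus one. Every pattern of even winding number takes these knots to knots of bounded slice genus.

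The rational slice genus of these knots, in the sense of Hedden and Raoux, is zero. This answers a question of theirs. The knots also show that the additivity of the Seifert framed rational slice genus, proved by Park, Wu, and Yang under a $\nu^+$-sharpness hypothesis, fails by an unbounded amount for every homologically nontrivial knot in a rational homology $3$-sphere. The proof combines strongly negative amphichiral knots with the two Veronese projective planes in $S^4$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a knot $K\subset S^3$, write $g_3(K)$ for the Seifert genus, and $g_4(K)$ and $\gtop(K)$ for the smooth and the topological (locally flat) slice genus. Let $P\subset S^1\times D^2$ be a pattern with winding number $w$. Schubert~\cite{Sch} proved that $g_3(P(K))-|w|\,g_3(K)$ takes the same value for all nontrivial knots $K$. In dimension four, parallel copies of a slice surface give
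\begin{equation}\label{eq:naive}
g_4(P(K))\leq |w|\,g_4(K)+C_P
\end{equation}
for a constant $C_P$. It is natural to ask how far this is from an equality. The question is basic to the theory of rational slice genus~\cite{WY,HR,PWY}, in which a knot is measured by the surfaces that its cables and braided satellites bound.

In many cases \eqref{eq:naive} is known to be essentially sharp. If the invariant $\nu^+$ of Hom and Wu~\cite{HW} satisfies $\nu^+(K)=g_4(K)$, then Sato~\cite[Corollary~1.4]{Sato} shows that
\[
g_4(K_{p,q})=p\,g_4(K)+\tfrac12(p-1)(q-1)
\]
for all coprime $p,q>0$. Feller, Miller, and Pinz\'on-Caicedo~\cite{FMP} verify that $g_4(P(K))/g_4(K)$ tends to $|w|$ along the torus knots $T_{2,2n+1}$. They also use Freedman's work to show that the factor $|w|$ can disappear in the topological category; for instance, $\gtop(K_{p,1})\leq g_3(K)$. To our knowledge, no knot was known, in either category, whose $(2,1)$-cable has smaller slice genus than the knot itself.

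\subsection*{Slice genus of cables and satellites}
Our main result is that the slice genus of the cable does not bound that of the companion at all.

\begin{thm}\label{thm:cable}
For every $n\geq1$ there is a knot $K_n\subset S^3$ such that
\[
\gtop(K_n)\geq n\qquad\text{and}\qquad g_4\bigl((K_n)_{2,1}\bigr)=1 .
\]
\end{thm}

The lower bound is topological and the upper bound is smooth, so the theorem applies to both categories. To replace $1$ by $0$ would be to find a non-slice knot with a slice cable. That is a well-known problem (see~\cite{CDR,DKMPS}), which we do not settle.

For the same knots, the growth of the slice genus of a satellite depends only on the parity of the winding number.

\begin{thm}\label{thm:patterns}
For every pattern $P$ with winding number $w$, there is a constant $C_P$ such that for all $n$,
\begin{align*}
g_4(P(K_n))&\leq C_P &&\text{if $w$ is even},\\
n-C_P\leq \gtop(P(K_n))\leq g_4(P(K_n))&\leq 2n+C_P &&\text{if $w$ is odd}.
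\end{align*}
\end{thm}

Cochran and Harvey~\cite{CH} studied satellite operators on the concordance group with the slice genus metric. They showed that an operator is bounded if $w=0$, and that it is a quasi-isometry, changing the slice genus by a bounded amount, if $|w|=1$. Together with Theorems~\ref{thm:cable} and~\ref{thm:patterns}, this determines when Schubert's formula holds coarsely in dimension four.

\begin{cor}
The function $K\mapsto |w|\,g_4(K)-g_4(P(K))$ is bounded if and only if $|w|\leq1$. No pattern of even winding number induces a quasi-isometric embedding of the smooth or the topological concordance group. \qed
\end{cor}

The lower bounds above come from a statement about closed surfaces. Let $X(K)$ be the result of attaching a $0$-framed $2$-handle to $B^4$ along $K$, and let $\alpha$ generate $H_2(X(K);\Z)\cong\Z$. In contrast with the Thurston norm, which is linear on rays, the minimal genus function of $X(K_n)$ oscillates.

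\begin{thm}\label{thm:trace}
In $X(K_n)$, every even multiple of $\alpha$ is represented by a smoothly embedded torus. Every connected locally flat surface representing an odd multiple of $\alpha$ has genus at least $n$.
\end{thm}

\subsection*{Rational slice genus}
There are two versions of the rational slice genus; both are recalled in Section~\ref{sec:rational}. The version $\lVert K\rVert_{Y\times I}$ of Hedden and Raoux~\cite{HR} allows surfaces whose boundary covers $K$ any number of times. They showed by example that such surfaces can be more efficient than ordinary slice surfaces, even for $Y=S^3$. They asked whether a non-slice knot in $S^3$ can have $\lVert K\rVert_{S^3\times I}=0$, or even arbitrarily small rational slice genus~\cite[Section~1.1]{HR}. They noted that the topological analogue has a positive answer by~\cite{FMP}. We answer the smooth question, with examples of arbitrarily large slice genus.

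\begin{thm}\label{thm:HR}
For all $m,n\geq1$, some satellite knot of $K_n$ whose pattern is a closed $2m$-braid has smooth slice genus at most one. In particular, $\lVert K_n\rVert_{S^3\times I}=0$.
\end{thm}

The second version is the Seifert framed rational slice genus $g_{Y\times I}$ of Wu and Yang~\cite{WY}. Park, Wu, and Yang~\cite[Corollary~1.4]{PWY} proved that
\begin{equation}\label{eq:additivity}
g_{Y\times I}(K'\#K)=g_{Y\times I}(K')+g_4(K)
\end{equation}
when $K'\subset Y$ is Floer simple and $K\subset S^3$ is $\nu^+$-sharp, meaning that $\max\{\nu^+(K),\nu^+(-K)\}=g_4(K)$. Without the hypothesis on $K$, tying in a local knot can cost far less than its slice genus.

\begin{thm}\label{thm:local}
Let $K'$ be a knot in a rational homology $3$-sphere $Y$, and let $p$ be its order in $H_1(Y;\Z)$. Then
\[
g_{Y\times I}(K'\#K_n)\leq g_{Y\times I}(K')+
\begin{cases}1&\text{if $p$ is even},\\ 1+2n/p&\text{if $p$ is odd}.\end{cases}
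\]
In particular, for every $K'$ with $p\geq2$, the two sides of \eqref{eq:additivity} differ by an unbounded amount as $K$ varies.
\end{thm}

The proofs start from strongly negative amphichiral knots. Kawauchi~\cite{Kaw} used a twisted $I$-bundle to show that these knots are slice in rational homology balls (see also~\cite{Lev}), and Miller~\cite{Mil} used Casson--Gordon invariants to show that their slice genus can be arbitrarily large. We borrow both ideas. The twisted $I$-bundle construction can be carried out in the disk bundle over $\mathbb{RP}^2$ with orientable total space and Euler number $0$, but this bundle does not embed in $S^4$. Our main observation is that adding two full twists to the knot changes the Euler number to $\pm2$, and that this bundle does embed. Its complement contains a second projective plane, which supplies the surface for the cable. The Casson--Gordon obstruction for the knot itself survives the twisting.

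\subsection*{Organization}
Section~\ref{sec:prelim} collects definitions and the results that we quote. Section~\ref{sec:upper} constructs the surfaces, and Section~\ref{sec:lower} establishes the genus bound. In Section~\ref{sec:examples} we define the knots $K_n$ and prove the theorems above. Surfaces are smooth unless they are called locally flat, and corners are rounded without comment.

\section{Preliminaries}\label{sec:prelim}

We write $N(K)$ for a tubular neighborhood of $K$. The cable $K_{p,q}$ winds $p$ times in the longitudinal direction. In particular, $K_{p,0}$ consists of $p$ coherently oriented, $0$-framed parallel copies of $K$.

\subsection{Rational slice genera}\label{sec:rational}
Let $K$ be a knot of order $p$ in a rational homology $3$-sphere $Y$. A \emph{Seifert framed rational slice surface} for $K$ is a compact, connected, oriented surface $F\subset Y\times I$ whose boundary lies on $\partial N(K)\times\{1\}$ and generates the kernel of $H_1(\partial N(K))\to H_1(Y\smallsetminus K)$. Its boundary winds $p$ times along $K$. With the normalization of~\cite{PWY},
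\[
g_{Y\times I}(K)=\min_F\frac{-\chi(F)}{2p}+\frac12 .
\]

Hedden and Raoux consider oriented surfaces $F$ mapped to $Y\times I$ so that the interior is embedded and the boundary covers $K\times\{1\}$ with any degree $d\geq1$. They define $\lVert K\rVert_{Y\times I}$ to be the infimum of $\chi^-(F)/2d$, where $\chi^-=\max\{-\chi,0\}$ on each component. An embedded surface bounded by a satellite of $K$ whose pattern is a closed $d$-braid gives such a surface, with the same topology~\cite[Section~2.3]{HR}.

\subsection{Normal Euler numbers}
We use two standard facts.
\begin{enumerate}
\item[(E1)] Every smooth projective plane in $S^4$ has normal Euler number $\pm2$~\cite{Mas}.
\item[(E2)] Let $F\subset B^4$ be a connected oriented surface bounded by an oriented link $L_1\cup L_2$ with framings $f_1,f_2$. The normal Euler number of $F$ relative to these framings is $f_1+f_2+2\lk(L_1,L_2)$, up to sign. If it vanishes, then the framings extend over $F$.
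\end{enumerate}

\subsection{Casson--Gordon signatures}
Let $M$ be the $0$-surgery on $K\subset S^3$, let $\wt M$ be its double cover, and let $\Sigma(K)$ be the double branched cover of $K$. Then
\[
H_1(\wt M)=H_1(\Sigma(K))\oplus\Z,
\]
where the second summand is generated by the preimage of a meridian. The deck transformation acts by $-1$ on the first summand and trivially on the second. Let $\phi$ be the projection to $\Z$.

A character $\psi\colon H_1(\Sigma(K))\to\C^*$ of prime power order defines a local system $\psi t^\phi$ on $\wt M$ with fiber $\C(t)$. For some $r>0$, the union of $r$ copies of $\wt M$ bounds a $4$-manifold over which $\phi$ extends and $\psi$ extends to a character of finite order. The Casson--Gordon invariant $\tau(K,\psi)\in W(\C(t))\otimes\Q$ is $1/r$ times the difference between the Witt classes of its twisted and ordinary intersection forms~\cite{CG}. It does not depend on the $4$-manifold, which may be topological.

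Let $\bar\sigma(K,\psi)$ be the average of the two one-sided limits at $t=1$ of the signature function of $\tau(K,\psi)$. Replacing $\phi$ by $w\phi$ with $w\neq0$ substitutes $t^w$ for $t$, which does not change this average. The definition therefore gives the first of the following two facts. The second is Litherland's satellite formula~\cite{Lit84} in winding number zero.

\begin{enumerate}
\item[(C1)] Suppose $\wt M=\partial Z$, the character $\psi$ extends to a finite order character $\psi'$ of $H_1(Z)$, and $w\phi$ extends to $\phi'\colon H_1(Z)\to\Z$ for some $w\neq0$. Then, with coefficients twisted by $\psi't^{\phi'}$,
\[
|\bar\sigma(K,\psi)|\leq\dim_{\C(t)}H_2(Z;\C(t))+b_2(Z).
\]
\item[(C2)] Let $K^0$ bound a disk with bands, with Seifert matrix $\Theta$. Lifts $\wt\eta_i$ of the meridians of the bands generate $H_1(\Sigma(K^0))$, with relation matrix $\Theta+\Theta^T$. Let $K$ be obtained by tying a knot $J_i$ into the $i$th band, for each $i$, without changing $\Theta$. Then
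\[
\bar\sigma(K,\psi)=\bar\sigma(K^0,\psi)+2\sum_i\sigma_{J_i}\bigl(\psi(\wt\eta_i)\bigr),
\]
where $\sigma_J$ is the Levine--Tristram signature function.
\end{enumerate}

\section{Cables of twisted symmetric knots}\label{sec:upper}

\subsection{Twisted symmetric knots}
Regard $S^3$ as $\partial(D^2\times D^2)$, with complex coordinates $(u,z)$, and set
\[
V=S^1\times D^2,\qquad V'=D^2\times S^1,\qquad \iota(u,z)=(-u,\bar z).
\]
The involution $\iota$ reverses the orientation of $S^3$. Its fixed points are $(0,\pm1)$, so it acts freely on $V$. The invariant unknot $O=\partial([-1,1]\times[-1,1])$ meets $V'$ in the two arcs $[-1,1]\times\{\pm1\}$.

Let $f\colon S^1\to S^1$ be a smooth map of degree $2$ or $-2$ that equals $1$ outside a small arc in the open upper half circle. Define $\Phi\colon V\to V$ by $\Phi(u,z)=(u,f(u)z)$.

\begin{defn}
A knot $L\subset S^3$ is \emph{symmetric} if $\iota(L)=L$ and $L$ coincides with $O$ in a neighborhood of $V'$. In this case we call
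\[
K=(L\cap V')\cup\Phi(L\cap V)
\]
a \emph{twisted symmetric knot}.
\end{defn}

Thus $L$ is strongly negative amphichiral, and $K$ is obtained from $L$ by giving two full twists to the strands that pass through a meridian disk of $V$. The goal of this section is the following theorem.

\begin{thm}\label{thm:upper}
Let $K$ be a twisted symmetric knot. Then $K_{2,1}$ or $K_{2,-1}$ bounds a surface of genus one in $B^4$. Moreover, for every $m\geq1$, so does some satellite knot of $K$ whose pattern is a closed $2m$-braid.
\end{thm}

\subsection{The Veronese projective planes}
View $S^4$ as the unit sphere in the space of traceless symmetric real $3\times3$ matrices, and denote the eigenvalues by $\lambda_1\geq\lambda_2\geq\lambda_3$. The Veronese surfaces
\[
\PP_+=\{\lambda_2=\lambda_3\},\qquad \PP_-=\{\lambda_1=\lambda_2\}
\]
are disjoint and smoothly embedded. Each is identified with $\mathbb{RP}^2$ by taking the eigenline of the simple eigenvalue.

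Conjugation by $\operatorname{diag}(-1,-1,1)$ is an isometric involution of $S^4$ that preserves $\PP_+$ and $\PP_-$. Its fixed set is the $2$-sphere $S$ of unit matrices
\[
\begin{pmatrix}a-c&b&0\\ b&-a-c&0\\0&0&2c\end{pmatrix}.
\]
The eigenvalues of such a matrix are $2c$ and $-c\pm\rho$, where $\rho=\sqrt{a^2+b^2}$. In order of decreasing $c$, the sphere $S$ therefore meets $\PP_+\cup\PP_-$ in a point of $\PP_+$, the circle $\ell_-=\{\rho=3c\}\subset\PP_-$, the circle $\ell_+=\{\rho=-3c\}\subset\PP_+$, and a point $o\in\PP_-$. Each $\ell_\pm$ is a projective line in $\PP_\pm$. Since $S$ is the fixed set of an involution preserving $\PP_\pm$, the intersection at $o$ is transverse, and $TS\cap T\PP_\pm=T\ell_\pm$ along $\ell_\pm$.

Let $\Delta\subset S$ be the disk bounded by $\ell_-$ that contains $\ell_+$ and $o$. We need coordinates near $\PP_+$ that are adapted to $\Delta$. Put
\[
Q=\bigl(V\times[-1,1]\bigr)\big/\,(v,r)\sim(\iota v,-r).
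\]

\begin{lem}\label{lem:model}
A small tubular neighborhood $\mathcal N$ of $\PP_+$ can be identified with $Q\cup(D^2\times D^2)$, where $[v,1]\in Q$ is glued to $\Phi(v)$, in such a way that $\Delta\cap\mathcal N$ is the union of
\[
\bigl((O\cap V)\times[-1,1]\bigr)/{\sim}\ \subset Q\qquad\text{and}\qquad[-1,1]\times[-1,1]\subset D^2\times D^2 .
\]
\end{lem}

\begin{proof}
Identify $\mathcal N$ with the normal disk bundle by the exponential map, which is equivariant. Then $\Delta\cap\mathcal N$ is the interval bundle of a line subbundle over $\ell_+$. This subbundle is trivial because $\Delta$ is orientable. Let $s$ be a unit section of it.

Write $\PP_+$ as the union of the M\"obius band $(S^1\times[-1,1])/(u,r)\sim(-u,-r)$ and the disk $D^2$, with $[u,1]$ glued to $u$. Do this so that $\ell_+$ is the union of the arc $\{1\}\times[-1,1]$ and the real diameter of $D^2$. Extend $s$ to a unit section over each of the two pieces separately. Over the M\"obius band, the orthogonal complement of $s$ is the nontrivial line bundle, since $S^4$ is orientable. The two parts of $\mathcal N$ are thereby identified with $Q$ and $D^2\times D^2$, with $s$ given by $z=1$ in both. In these coordinates $\Delta\cap\mathcal N$ has the required form. All the coordinate changes below preserve this form.

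After conjugating $z$ in one piece if necessary, the gluing map is $(u,z)\mapsto(u,f_0(u)z)$ for some $f_0\colon S^1\to S^1$ with $f_0(\pm1)=1$. Up to sign, $\deg f_0$ is the normal Euler number, so it is $\pm2$ by (E1). Conjugating $z$ in both pieces changes its sign, so we may assume that $\deg f_0=\deg f$. Then $f/f_0$ has opposite degrees on the upper and lower half circles.

We may change the coordinate on $Q$ by $z\mapsto\gamma(u)z$ for any $\gamma\colon S^1\to S^1$ with $\gamma(-u)=\overline{\gamma(u)}$ and $\gamma(\pm1)=1$. Such maps realize every pair of opposite degrees on the two half circles. We may therefore assume that $f/f_0$ has degree zero on each of them. It then extends to a map $D^2\to S^1$ that equals $1$ on the real diameter. Multiplying the coordinate $z$ on $D^2\times D^2$ by this extension turns the gluing map into $\Phi$.
\end{proof}

\subsection{Construction of the surfaces}
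Let $K_{2,q}\cup\mu$ denote the link formed by a cable in the interior of $N(K)$ and a meridian $\mu$ of $K$ that encircles both of its strands.

\begin{prop}\label{prop:annulus}
Let $K$ be a twisted symmetric knot. For some odd $q$ and some orientation of $\mu$, the link $K_{2,q}\cup\mu$ is the oriented boundary of an annulus in $B^4$, and
\[
q+\lk(K_{2,q},\mu)=\pm1 .
\]
\end{prop}

\begin{proof}
Let $L$ be the symmetric knot from which $K$ is obtained. The set $L\cap V$ consists of two arcs. They are exchanged by $\iota$, because $\iota$ has no fixed point in $V$. Hence
\[
R=\bigl((L\cap V)\times[-1,1]\bigr)/{\sim}
\]
is an embedded rectangle in $Q$. In the model of Lemma~\ref{lem:model}, it meets $D^2\times D^2$ in the two arcs $\Phi(L\cap V)\subset K$.

Consider the union of $R$ with the cone on $K$ in $D^2\times D^2$. It is a disk with one band attached, and it coincides with $\Delta\cap\mathcal N$ near $\partial\mathcal N$. So it has two boundary circles and is an annulus. Substituting it for the annulus $\Delta\cap\mathcal N$ changes $\Delta$ into a disk with one singular point, whose link is $K$. Nothing has changed near $\PP_-$.

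Delete a small open ball about the singular point. What remains of $S^4$ is a $4$-ball $B$, which we orient so that the knot in its boundary is $K$. We have found a projective plane $\PP_-\subset\operatorname{int}B$ and a smooth annulus $A_0\subset B$ from $K$ to $\ell_-$. The annulus is not tangent to $\PP_-$ along $\ell_-$, and its interior meets $\PP_-$ only at $o$, transversely.

Extend $A_0$ slightly beyond $\ell_-$, and choose a tubular neighborhood $U=S^1\times[0,3]\times D^2$ with the following properties:
\begin{itemize}
\item $A_0=S^1\times[0,2]\times\{0\}$, and $U\cap\partial B=S^1\times\{0\}\times D^2=N(K)$;
\item $U\cap\PP_-$ consists of a disk $\{\mathrm{pt}\}\times\{1\}\times D^2$ through $o$, and a M\"obius band in $S^1\times\{2\}\times D^2$ that meets each meridian disk in a diameter.
\end{itemize}
The closure $B'$ of $B\smallsetminus U$ is again a $4$-ball. Pushing across $U$ identifies $\partial B'$ with $\partial B$, and identifies the solid torus
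\[
S^1\times\bigl(([0,3]\times\partial D^2)\cup(\{3\}\times D^2)\bigr)
\]
with $N(K)$. The tori $S^1\times\{2\}\times\partial D^2$ and $S^1\times\{1\}\times\partial D^2$ become concentric tori in $N(K)$, the first inside the second. The surface $A=\PP_-\cap B'$ is a projective plane with a M\"obius band and a disk removed, so it is an annulus. Its boundary consists of a cable $K_{2,q}$ on the inner torus and a meridian $\mu$ on the outer torus. Orient $A$ so that the cable runs in the direction of $K$.

The vector field in the $[0,3]$-direction is a nowhere zero normal field on $U\cap\PP_-$. Along $\partial A$ it is tangent to $\partial B'$ and transverse to the two tori. It therefore gives the framing $2q$ on $K_{2,q}$ and the framing $0$ on $\mu$. By (E1) and (E2), we have $2q+2\lk(K_{2,q},\mu)=\pm2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $A$ be the annulus of Proposition~\ref{prop:annulus}, and write $\lk(K_{2,q},\mu)=2\epsilon$ with $\epsilon=\pm1$. Use coordinates $(\theta,re^{i\varphi})$ on $N(K)$ in which $K_{2,q}$ is a closed braid in $\{r<1/2\}$, oriented by increasing $\theta$, and $\mu=\{\theta=0,\ r=3/4\}$.

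Fix $m\geq1$ and a small $\delta>0$. Take a helix on the torus $\{r=3/4\}$ that starts and ends at $\varphi=0$ and turns $m$ times in the direction of $\mu$ as $\theta$ increases from $0$ to $\delta$. Close it up by a return arc in $\{\varphi=0\}$ lying just inside this torus, and call the resulting knot $\mu_m$. It lies in a tubular neighborhood $N(\mu)$, in which it is isotopic to a closed $m$-braid.

Identify a tubular neighborhood of $A$ with $N(\mu)\times I$. It contains an annulus joining $\mu_m$ to a closed $m$-braid $C$ in a thin neighborhood of $K_{2,q}$. The knot $C$ is a closed $2m$-braid in $N(K)$. After a braid isotopy, its strands are parallel to the $\theta$-direction for $0\leq\theta\leq\delta$, and exactly one of them lies in $\{\varphi=0\}$.

This strand and the return arc of $\mu_m$ are oppositely oriented. The rectangle between them in $\{\varphi=0\}$ is thus an oriented band. Attaching it to the annulus gives a surface of genus one with connected boundary. The boundary is obtained from $C$ by letting one strand move out radially, follow the helix, and move back in. After a small perturbation it is a closed $2m$-braid in $N(K)$.

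If $m=1$, then $C=K_{2,q}$, and the band move makes one strand circle the other once with sign $\epsilon$. The resulting knot is $K_{2,q+2\epsilon}$, and $q+2\epsilon=\pm1$ by Proposition~\ref{prop:annulus}.
\end{proof}

\section{A genus bound for odd homology classes}\label{sec:lower}

The next proposition is a weak form of Gilmer's slice genus bound~\cite{Gil}, adapted to closed surfaces in $X(K)$. The proof follows the method of~\cite{CG,Gil}.

\begin{prop}\label{prop:lower}
Suppose that $w$ is odd and that $w\alpha\in H_2(X(K))$ is represented by a connected locally flat surface $F$ of genus $g$. If $\dim H_1(\Sigma(K);\F_5)>2g$, then there is a nontrivial character $\psi$ of $H_1(\Sigma(K))$, of order a power of $5$, such that $|\bar\sigma(K,\psi)|\leq8g$.
\end{prop}

\begin{proof}
The intersection form of $X(K)$ is zero. So $F$ has a neighborhood $F\times D^2$~\cite[Section~9.3]{FQ}, and its exterior $E$ has $H_1(E)\cong\Z$, generated by a meridian of $F$. Choose the product structure so that $H_1(F\times\{1\})\to H_1(E)$ vanishes. Form $W=E\cup(H\times S^1)$, where $H$ is a handlebody bounded by $F$. Then
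\[
\partial W=M,\qquad H_1(W)\cong\Z,\qquad\chi(W)=2g .
\]
The cocore of the $2$-handle has intersection number $\pm w$ with $F$, so $H_1(M)\to H_1(W)$ is multiplication by $\pm w$. Since $w$ is odd, the double cover $\wt W$ has boundary $\wt M$.

Let $W_\infty$ be the infinite cyclic cover of $W$, and let $T$ generate its deck group. Since $H_1(W)\cong\Z$, the Wang sequence shows that $T-1$ is surjective on $H_1(W_\infty;\Bbbk)$ for every field $\Bbbk$. In particular, $H_1(W_\infty;\F_5)$ is finite dimensional. Over $\F_2$, the map $T^2-1=(T-1)^2$ is also surjective, so $b_1(\wt W)=1$. For both $W$ and $\wt W$, the rational first homology comes from the connected boundary, so $b_3=0$. It follows that
\[
b_2(W)=2g,\qquad b_2(\wt W)=4g .
\]

Write $H^-_*$ for the $(-1)$-eigenspace of the deck transformation on homology with coefficients in $\Z_{(5)}$. Then $H_1^-(\wt W)$ is finite and $H_2^-(\wt W)$ has rank $2g$. The group $H_1^-(\wt M)$ is the $5$-primary part of $H_1(\Sigma(K))$, and $H_0^-(\wt M)=H_2^-(\wt M)=0$.

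We claim that $H_1^-(\wt M)\to H_1^-(\wt W)$ is nonzero. Otherwise $H_1^-(\wt W)\cong H_1^-(\wt W,\wt M)$, and there is an exact sequence
\[
0\longrightarrow H_2^-(\wt W)\longrightarrow H_2^-(\wt W,\wt M)\longrightarrow H_1^-(\wt M)\longrightarrow0 .
\]
By duality and universal coefficients, the torsion subgroups of the first two groups are isomorphic to $H_1^-(\wt W,\wt M)$ and $H_1^-(\wt W)$, respectively. They have the same order, so the first maps onto the second. Hence $H_1^-(\wt M)$ is a quotient of a free module of rank $2g$, contrary to the hypothesis. This proves the claim.

Choose a character $\psi'$ of the finite $5$-group $H_1^-(\wt W)$ whose pullback $\psi$ to $H_1^-(\wt M)$ is nontrivial. Regard both as characters of integral homology, by projection to the eigenspace. Then $\psi$ is trivial on the preimage of a meridian, so it is a character of $H_1(\Sigma(K))$. Let $\phi'\colon H_1(\wt W)\to\Z$ classify the cover $W_\infty\to\wt W$. It restricts to $\pm w\phi$ on $\wt M$.

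It remains to compute the homology twisted by $\psi't^{\phi'}$. Replace $W$ by a homotopy equivalent finite complex. The twisted chain complex of $\wt W$ is defined over $\Z[\omega][t^{\pm1}]$, where $\omega\neq1$ is a root of unity of order a power of $5$. Modulo $\omega-1$, it becomes the chain complex of $W_\infty$ over $\F_5$, whose first homology is a torsion $\F_5[t^{\pm1}]$-module. The rank of a matrix cannot increase under reduction, so $H_1(\wt W;\C(t))=0$. Also $H_0(\wt W;\C(t))=H_0(\wt M;\C(t))=0$, since $w\neq0$. Thus $H_1(\wt W,\wt M;\C(t))=0$, and $H_3(\wt W;\C(t))=0$ by duality. Consequently
\[
\dim H_2(\wt W;\C(t))=\chi(\wt W)=4g,
\]
and (C1) gives $|\bar\sigma(K,\psi)|\leq8g$.
\end{proof}

\section{Examples and proofs of the main results}\label{sec:examples}

\subsection{The knots $K_n$}
Fix $n\geq1$, and choose $h\in\{2n,2n+1\}$ not divisible by $5$. Let $J_1,\dots,J_h$ be knots, to be specified below. We build a symmetric knot as the boundary of a disk with $2h$ bands.

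The balls $H_\pm=\{\pm\operatorname{Re}u\geq0\}\subset S^3$ are exchanged by $\iota$. Their common boundary $S_0$ is the union of the disk $\Pi=S_0\cap\{\operatorname{Im}z\geq0\}$ and the disk $\iota(\Pi)$. On the circle $\partial\Pi$, the involution is a reflection fixing $(0,\pm1)$. Choose $2h$ points on the segment $\{i\}\times(-1,1)\subset\partial\Pi$. They divide the half $\partial\Pi\cap\{\operatorname{Im}u\geq0\}$ into consecutive edges $E_0,\dots,E_{2h}$. With $E_j'=\iota(E_j)$, the disk $\Pi$ is a polygon whose edges, in cyclic order, are
\[
E_0,E_1,\dots,E_{2h},E'_{2h},\dots,E_1',E_0' .
\]

In $H_+$, choose a half disk $D_0$ meeting $S_0$ in $E_0$, and bands $A_1,\dots,A_h$ such that $A_j$ meets $S_0$ in its two ends $E_{2j}$ and $E'_{2j-1}$. These pairs of ends do not interleave on $\partial\Pi$, so we may start with disjoint, untwisted, boundary parallel bands. We then add one full twist to each $A_j$ and tie $J_j$ into it. Closing up the cores by disjoint chords of $\Pi$ gives a split link $a_1\cup\dots\cup a_h$, in which $a_j$ has knot type $J_j$. We choose the twist so that $a_j$ has surface framing $+1$.

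Put $B_j=\iota(A_j)\subset H_-$, and let
\[
F_L=\Pi\cup D_0\cup\iota(D_0)\cup\bigcup_{j=1}^h(A_j\cup B_j).
\]
The ends of $B_k$ are $E_{2k-1}$ and $E'_{2k}$, and they interleave with the ends of $A_j$ exactly when $j=k$. So $F_L$ is an orientable surface of genus $h$ with connected boundary $L$. Each edge of $\Pi$ has exactly one piece attached to it. Hence $L$ consists of the free sides of the attached pieces, and $\iota(L)=L$.

The only endpoints of the tangle $L\cap H_+$ in the annulus $V'\cap S_0$ are $(0,\pm1)$, and $V'\cap H_+$ can be shrunk into a thin collar of this annulus. After an isotopy of $H_+$ rel boundary, copied to $H_-$ by $\iota$, the knot $L$ therefore agrees with $O$ near $V'$. So $L$ is symmetric.

Take $u_0\in S^1$ close to $i$ with $\operatorname{Re}u_0<0$. The meridian disk $\Omega=\{u_0\}\times D^2$ meets $F_L$ in exactly $h$ arcs. They are parallel to $E_1,E_3,\dots,E_{2h-1}$, lie in the interior of $\Omega$, and cut across $B_1,\dots,B_h$. Choose $f$ to equal $1$ away from $u_0$, with the sign that makes the twists right-handed. The resulting twisted symmetric knot $K$ bounds the genus $h$ surface $F_K$ obtained from $F_L$ by giving two full twists to the bands $B_1,\dots,B_h$ together.

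\begin{lem}\label{lem:seifert}
Let $\Theta$ be the Seifert matrix of $F_K$ in the basis given by the bands, suitably oriented, and let $\mathbf E$ be the $h\times h$ matrix with all entries $1$. Then
\[
\Theta+\Theta^T=\begin{pmatrix}2I&I\\ I&-2I+4\mathbf E\end{pmatrix}.
\]
Consequently:
\begin{enumerate}
\item $\sigma_K(-1)=2$;
\item the characters of $H_1(\Sigma(K))$ of order a power of $5$ correspond to the vectors $x\in\F_5^h$ with $\sum_jx_j=0$. The character given by $x$ takes the values $\zeta^{x_j}$ and $\zeta^{-2x_j}$ on the lifted meridians of $A_j$ and $B_j$, where $\zeta=e^{2\pi i/5}$.
\end{enumerate}
\end{lem}

\begin{proof}
First consider $F_L$. Let $b_j$ be the core of $B_j$, closed up by a chord of $\Pi$. The disks $\Pi$ and $\iota(\Pi)$ are isotopic rel boundary through $H_+$. So the framed link $\bigcup b_j$ is isotopic to $\iota(\bigcup a_j)$, which is a split link with framings $-1$. The push-off of $a_j$ to one side of $F_L$ lies in the interior of $H_+$, and so does not link $b_k$. The push-off to the other side then has linking number $\pm a_j\cdot b_k=\pm\delta_{jk}$ with $b_k$.

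Orient the $b_j$ so that they cross $\Omega$ in the same direction, and orient the $a_j$ so that these linking numbers are $\delta_{jk}$. The two full twists add $2$ to every Seifert pairing between $b_j$ and $b_k$, and change no other pairing. This gives the matrix.

The eigenvalues of $\mathbf E$ are $0$, with multiplicity $h-1$, and $h$. Over $\mathbb R$, the form is thus the sum of $h-1$ copies of the indefinite form $\left(\begin{smallmatrix}2&1\\1&-2\end{smallmatrix}\right)$ and the positive definite form $\left(\begin{smallmatrix}2&1\\1&4h-2\end{smallmatrix}\right)$. This proves (1).

For (2), write a character additively, with values $x_j,y_j\in\Z[1/5]/\Z$ on the lifted meridians of $A_j,B_j$. The relations are
\[
2x_j+y_j=0,\qquad x_j-2y_j+4\sum_ky_k=0 .
\]
With $\xi=\sum_kx_k$, they become $y_j=-2x_j$ and $5x_j=8\xi$. Summing over $j$ gives $(8h-5)\xi=0$. Since $5\nmid h$, we get $\xi=0$ and $5x_j=0$. Conversely, every such $x$ gives a solution.
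\end{proof}

Let $K^0$ be the knot obtained by this construction when all the $J_j$ are trivial. Choose an integer $d$ such that
\[
8d>8n+|\bar\sigma(K^0,\psi)|
\]
for each of the finitely many characters $\psi$ in Lemma~\ref{lem:seifert}(2). Let $J_j$ be the connected sum of $2^jd$ copies of $T_{2,5}$.

\begin{lem}\label{lem:odd}
With these choices, every connected locally flat surface in $X(K)$ that represents an odd multiple of $\alpha$ has genus at least $n$.
\end{lem}

\begin{proof}
The knot $K$ is obtained from $K^0$ by tying $J_j$ into $A_j$ and its mirror image into $B_j$. Let $\psi$ correspond to a vector $x\neq0$. By (C2),
\[
\bar\sigma(K,\psi)-\bar\sigma(K^0,\psi)=2\sum_{j=1}^h\bigl(\sigma_{J_j}(\zeta^{x_j})-\sigma_{J_j}(\zeta^{-2x_j})\bigr).
\]
The signature of $T_{2,5}$ is $-2$ at $\zeta^{\pm1}$ and $-4$ at $\zeta^{\pm2}$. So the right-hand side equals $4d\sum_{x_j\neq0}\pm2^j$. A nonempty signed sum of distinct powers $2^j$ with $j\geq1$ has absolute value at least $2$. Hence $|\bar\sigma(K,\psi)|>8n$ for every nontrivial $\psi$ of order a power of $5$.

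Suppose that there were a surface of genus $g\leq n-1$. By Lemma~\ref{lem:seifert}(2),
\[
\dim H_1(\Sigma(K);\F_5)=h-1\geq2n-1>2g .
\]
Proposition~\ref{prop:lower} then gives a nontrivial $\psi$ with $|\bar\sigma(K,\psi)|\leq8g$, a contradiction.
\end{proof}

By Theorem~\ref{thm:upper}, either $K$ or its mirror image has a $(2,1)$-cable that bounds a surface of genus one. We define $K_n$ to be this knot. The conclusion of Lemma~\ref{lem:odd}, the second assertion of Theorem~\ref{thm:upper}, and the existence of a genus $h$ Seifert surface are all unaffected by mirroring.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:cable}]
A locally flat surface in $B^4$ bounded by $K_n$, capped off with the core of the $2$-handle, represents $\pm\alpha$. So $\gtop(K_n)\geq n$ by Lemma~\ref{lem:odd}. The cable $(K_n)_{2,1}$ bounds a surface of genus one by the definition of $K_n$. By the cabling formula for signatures~\cite{Lit79} and Lemma~\ref{lem:seifert}(1), its Levine--Tristram signature at $i$ is $\sigma_{K_n}(-1)=\pm2$. So it is not slice.
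\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HR}]
The first assertion is part of Theorem~\ref{thm:upper}. By Section~\ref{sec:rational}, it gives $\lVert K_n\rVert_{S^3\times I}\leq1/(4m)$ for every $m$.
\end{proof}

The remaining upper bounds all follow from one lemma.

\begin{lem}\label{lem:parallel}
For every $p\geq1$, the link $(K_n)_{p,0}$ bounds an oriented surface $G_p\subset B^4$ without closed components such that
\[
-\chi(G_p)=\begin{cases}p&\text{if $p$ is even},\\ p-2+2h&\text{if $p$ is odd}.\end{cases}
\]
The surface $G_2$ is connected and has genus one.
\end{lem}

\begin{proof}
One oriented band move turns $(K_n)_{2,1}$ into $(K_n)_{2,0}$. Attaching this band to the genus one surface gives $G_2$. By (E2), the $0$-framings of the two boundary components extend over $G_2$. So $k$ disjoint parallel copies of $G_2$ have boundary $(K_n)_{2k,0}$, and we take their union to be $G_{2k}$.

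For odd $p$, place $(K_n)_{p,0}$ on $\partial N(K_n)$. One component bounds a genus $h$ Seifert surface that misses the other components. Push this surface into a collar of $S^3$, extend the other components across the collar as a product, and cap them off with $G_{p-1}$, where $G_0=\varnothing$. The result has $-\chi=(2h-1)+(p-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
The odd case is Lemma~\ref{lem:odd}. Capping off $G_2$ with two parallel cores of the $2$-handle gives a torus that represents $2\alpha$. It has a neighborhood $S^1\times(S^1\times D^2)$. For $k\geq1$, the product of $S^1$ with a $(k,1)$-curve in $S^1\times D^2$ is a torus representing $2k\alpha$. Negative multiples are obtained by reversing orientation, and the zero class is represented by a torus in a ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patterns}]
After reversing $P$ if necessary, assume $w\geq0$. The pattern is homologous to $w$ parallel cores of $S^1\times D^2$. Fix a connected oriented cobordism between the two in $S^1\times D^2\times I$. Placing it in $N(K_n)\times I$ and gluing on $G_w$ gives a connected surface bounded by $P(K_n)$. By Lemma~\ref{lem:parallel}, its genus depends only on $P$ if $w$ is even. If $w$ is odd, its genus is $h\leq2n+1$ plus a constant depending only on $P$.

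For the lower bound, fix a connected oriented surface in $D^2\times D^2$ bounded by $P\subset S^1\times D^2$, of genus $g_P$. Inside the $2$-handle of $X(K_n)$, it caps off any locally flat surface bounded by $P(K_n)$ to a closed surface in the class $\pm w\alpha$. If $w$ is odd, Lemma~\ref{lem:odd} gives $\gtop(P(K_n))+g_P\geq n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $F'$ be a Seifert framed rational slice surface realizing $g_{Y\times I}(K')$. Capping off inessential boundary circles with disks, and adjacent oppositely oriented ones with annuli, does not decrease $\chi(F')$. So we may assume that $\partial F'$ is a coherently oriented cable link, with $p$ strands along $K'$.

Tie $K_n$ into the solid torus $N(K')$ without twisting. The longitude of $K_n$ is null-homologous in its exterior, so this carries $\partial F'$ to the Seifert framed cable link of $K'\#K_n$. This link is obtained from the split union of $\partial F'$ and a local copy of $(K_n)_{p,0}$ by $p$ parallel oriented band moves. It therefore bounds a connected surface in $Y\times I$ with Euler characteristic $\chi(F')+\chi(G_p)-p$. Hence
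\[
g_{Y\times I}(K'\#K_n)\leq g_{Y\times I}(K')+\frac{p-\chi(G_p)}{2p}.
\]
By Lemma~\ref{lem:parallel}, the last term is $1$ if $p$ is even, and $1+(h-1)/p\leq1+2n/p$ if $p$ is odd. For $p\geq2$ it is at most $1+2n/3$, whereas $g_4(K_n)\geq n$.
\end{proof}

\begin{thebibliography}{DKMPS24}

\bibitem[CG86]{CG} A.~J. Casson and C.~McA. Gordon, \emph{Cobordism of classical knots}, \`A la recherche de la topologie perdue, Progr. Math. 62, Birkh\"auser, 1986, 181--199.

\bibitem[CDR14]{CDR} T.~D. Cochran, C.~W. Davis, and A.~Ray, \emph{Injectivity of satellite operators in knot concordance}, J. Topol. 7 (2014), 948--964.

\bibitem[CH18]{CH} T.~D. Cochran and S.~Harvey, \emph{The geometry of the knot concordance space}, Algebr. Geom. Topol. 18 (2018), 2509--2540.

\bibitem[DKMPS24]{DKMPS} I.~Dai, S.~Kang, A.~Mallick, J.~Park, and M.~Stoffregen, \emph{The $(2,1)$-cable of the figure-eight knot is not smoothly slice}, Invent. Math. 238 (2024), 371--390.

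\bibitem[FMP22]{FMP} P.~Feller, A.~N. Miller, and J.~Pinz\'on-Caicedo, \emph{The topological slice genus of satellite knots}, Algebr. Geom. Topol. 22 (2022), 709--738.

\bibitem[FQ90]{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton Math. Ser. 39, Princeton University Press, 1990.

\bibitem[Gil82]{Gil} P.~M. Gilmer, \emph{On the slice genus of knots}, Invent. Math. 66 (1982), 191--197.

\bibitem[HR23]{HR} M.~Hedden and K.~Raoux, \emph{A $4$-dimensional rational genus bound}, arXiv:2308.16853.

\bibitem[HW16]{HW} J.~Hom and Z.~Wu, \emph{Four-ball genus bounds and a refinement of the Ozsv\'ath--Szab\'o tau invariant}, J. Symplectic Geom. 14 (2016), 305--323.

\bibitem[Kaw09]{Kaw} A.~Kawauchi, \emph{Rational-slice knots via strongly negative-amphicheiral knots}, Commun. Math. Res. 25 (2009), 177--192.

\bibitem[Lev23]{Lev} A.~S. Levine, \emph{A note on rationally slice knots}, New York J. Math. 29 (2023), 1363--1372.

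\bibitem[Lit79]{Lit79} R.~A. Litherland, \emph{Signatures of iterated torus knots}, Topology of low-dimensional manifolds, Lecture Notes in Math. 722, Springer, 1979, 71--84.

\bibitem[Lit84]{Lit84} R.~A. Litherland, \emph{Cobordism of satellite knots}, Four-manifold theory, Contemp. Math. 35, Amer. Math. Soc., 1984, 327--362.

\bibitem[Mas69]{Mas} W.~S. Massey, \emph{Proof of a conjecture of Whitney}, Pacific J. Math. 31 (1969), 143--156.

\bibitem[Mil22]{Mil} A.~N. Miller, \emph{Amphichiral knots with large $4$-genus}, Bull. Lond. Math. Soc. 54 (2022), 624--634.

\bibitem[PWY26]{PWY} J.~Park, Z.~Wu, and J.~Yang, \emph{Local knots, $\nu^+$-sharp knots, and rational slice genus}, arXiv:2603.18619.

\bibitem[Sat18]{Sato} K.~Sato, \emph{A full-twist inequality for the $\nu^+$-invariant}, Topology Appl. 245 (2018), 113--130.

\bibitem[Sch53]{Sch} H.~Schubert, \emph{Knoten und Vollringe}, Acta Math. 90 (1953), 131--286.

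\bibitem[WY23]{WY} Z.~Wu and J.~Yang, \emph{Rational genus and Heegaard Floer homology}, arXiv:2307.06807.

\end{thebibliography}

\end{document}
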